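\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\def\qed{\hfill $\square$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pf}[1]{\medskip\noindent\textit{\textbf{Proof#1}}. }

\begin{document}
\begin{center}
{\Large\textbf{On the orbital magnetism of Coulomb crystals: The Larmor\\ and Van Vleck contributions for interacting electrons.}}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the zero-temperature orbital magnetism of a 3-dimensional crystal of closed-shell atoms or molecules. The crystal is described by the many-body Schr\"odinger operator with fixed point nuclei and unscreened Coulomb forces. For a large but fixed lattice spacing $R$, we prove that the ground-state energy per cell in a weak uniform magnetic field has a thermodynamic limit, and that this limit has any prescribed number of derivatives in the field if $R$ is large enough. In particular, the bulk zero-field orbital susceptibility exists. Per molecule, it equals the sum of the Larmor and Van Vleck contributions of the isolated, fully correlated molecule, up to $\mathcal{O}(R^{-3+\varepsilon})$. For helium, all the assumptions are verified. The proof rewrites the crystal as a gas of neutral space-time polymers and controls their non-summable dipolar forces by a renormalization group.
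\end{abstract}

\noindent\textbf{MSC-2020 number}: 81V70, 82B10, 82B28, 82D20, 82D40.

\tableofcontents

\section{Introduction \& the main result.}

\subsection{A historical review.}

Langevin \cite{La} attributed diamagnetism to the response of the electronic orbits inside each molecule. Van Vleck \cite{VV} gave the quantum version of this theory. For a molecule with a non-degenerate ground state, second-order perturbation theory produces a negative term, the Larmor contribution, and a non-negative one, the Van Vleck contribution. The susceptibility of a closed-shell solid is then obtained by multiplying their sum by the density of molecules. This last step is an assumption about a system of infinitely many interacting electrons.

The rigorous theory of bulk orbital susceptibility has been developed for independent electrons. We mention \cite{ABN} for the Landau formula, \cite{HS} for the de Haas--van Alphen effect, \cite{BCS} for the Landau--Peierls formula and \cite{BS} for disordered media. The work closest to ours is by Savoie \cite{Sa}. He placed a non-interacting Fermi gas in a lattice of distant, compactly supported wells, and recovered the two contributions as the leading term of the zero-temperature susceptibility. Recent physics papers treat Bloch insulators \cite{Ve}, the Hartree--Fock approximation \cite{HL}, and the magnetization with short-range interactions \cite{CS}.

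For the many-body Coulomb problem, the thermodynamic limit of a crystal was constructed in \cite{Fe,HLS}, and \cite{HLS} also covers quantum nuclei in a magnetic field. These results do not give a second derivative in the field. Distant atoms were analyzed in \cite{AS,An} in connection with the van der Waals law; the two-sided estimate of \cite{An} needs a separation of order $N^{4/3}$ for $N$ electrons. Convergent expansions around product states \cite{BKU,DFF} are uniform in the volume, but need summable interactions. Non-summable dipolar forces have been controlled for classical gases by renormalization group methods \cite{GK,BY,DH,Di}.

\subsection{Why does the question remain?}

Van Vleck's formula concerns correlated electrons bound by Coulomb forces. It is natural to ask whether it follows from their Hamiltonian when the limits are taken in the physical order: first infinite volume, then zero field, and large spacing last. There are two obstacles.

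First, energy estimates cannot decide the question. An error in the energy per cell, even one exponentially small in $R$, says nothing about a second derivative at fixed $R$. Since the vector potential grows linearly, an arbitrarily small density of mobile charges could dominate the response. Second, the fluctuating dipoles of the molecules interact like $|x|^{-3}$, which is not summable in three dimensions.

This paper overcomes both obstacles. To our knowledge, even the existence of the zero-temperature susceptibility had not been proved for a many-body Coulomb crystal.

\subsection{The setting and the main result.}

We use atomic units. A \textit{molecule} consists of nuclei of charges $z_a>0$ at distinct points $y_a\in\R^3$, with $Z:=\sum_a z_a\in\mathbb{N}^*$. An atom is the case of one nucleus, placed at the origin. Let $\mathbf{a}(x):=\frac12(-x_2,x_1,0)$ and let $b$ be the cyclotron frequency. On $\bigwedge^N L^2(\R^3;\mathbb{C}^2)$ define:
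\begin{equation*}
H_N(b):=\sum_{i=1}^N\Big\{\frac12\big(-i\nabla_i-b\mathbf{a}(x_i)\big)^2-\sum_a\frac{z_a}{|x_i-y_a|}\Big\}+\sum_{i<l}\frac{1}{|x_i-x_l|}+\sum_{a<a'}\frac{z_az_{a'}}{|y_a-y_{a'}|}.
\end{equation*}
The spin enters only through the Pauli principle. Let $E_N$ be the bottom of the spectrum of $H_N(0)$. By Zhislin's theorem, $E_Z$ is an isolated eigenvalue. We assume:
\begin{itemize}
\item[$(\mathscr{A}_{\mathrm{nd}})$] The eigenvalue $E_Z$ is simple.
\item[$(\mathscr{A}_{\mathrm{c}})$] There is $\mu<0$ such that $E_N-E_Z>\mu(N-Z)$ for all $N\neq Z$.
\end{itemize}
Let $\Phi$ be the normalized ground state and $\mathsf{L}_3$ the third component of the total orbital angular momentum. One can take $\Phi$ real, so $\mathsf{L}_3\Phi\perp\Phi$. With the inverse taken on $\Phi^\perp$, set:
\begin{equation}\label{LV}
\mathscr{X}_{La}:=-\frac14\sum_{i=1}^Z\big\langle\Phi,(x_{i,1}^2+x_{i,2}^2)\Phi\big\rangle,\qquad
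\mathscr{X}_{vV}:=\frac12\big\langle \mathsf{L}_3\Phi,(H_Z(0)-E_Z)^{-1}\mathsf{L}_3\Phi\big\rangle.
\end{equation}

To build the crystal, divide the torus $(\R/nR\Z)^3$ into $n^3$ cubic cells of side $R$. Place a copy of the molecule at the centre of each cell. The periodic Coulomb potential is $V_n(x):=4\pi(nR)^{-3}\sum_{k\neq0}|k|^{-2}\e^{ik\cdot x}$, where $k$ runs over the dual lattice. We call $b$ \textit{admissible} if $b(nR)^2\in2\pi\Z$. For such $b$, impose any magnetic-periodic boundary conditions and consider $Zn^3$ electrons with Hamiltonian:
\begin{equation}\label{Hcr}
H_{R,n}(b):=\sum_{i=1}^{Zn^3}\frac12\big(-i\nabla_i-b\mathbf{a}(x_i)\big)^2+\sum_{\imath<\jmath}z_\imath z_\jmath V_n(x_\imath-x_\jmath).
\end{equation}
The indices $\imath,\jmath$ run over all the particles, namely the electrons (of charge $-1$) and the fixed nuclei. Let $E_{R,n}(b)$ be the fermionic ground-state energy, and let $I_R:=[-(\ln R)^{-9},(\ln R)^{-9}]$.

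\begin{theorem}\label{main}
Assume $(\mathscr{A}_{\mathrm{nd}})$ and $(\mathscr{A}_{\mathrm{c}})$. For each integer $p\geq3$ there is $R_p$ such that the following holds for $R\geq R_p$.\\
$\mathrm{(i)}$. There is an even continuous function $e_R$ on $I_R$ such that, as $n\to\infty$ along the powers of two:
\begin{equation*}
\max_{b\in I_R\ \mathrm{admissible}}\big|n^{-3}E_{R,n}(b)-e_R(b)\big|\longrightarrow0.
\end{equation*}
$\mathrm{(ii)}$. $e_R\in W^{p,\infty}(I_R)\subset\mathcal{C}^{p-1}(I_R)$. In particular, the bulk zero-field orbital susceptibility at zero temperature, $\mathcal{X}_R:=-R^{-3}e_R''(0)$, exists.\\
$\mathrm{(iii)}$. For every $\varepsilon>0$, as $R\to\infty$:
\begin{equation}\label{asym}
\mathcal{X}_R=\frac{1}{R^3}\big(\mathscr{X}_{La}+\mathscr{X}_{vV}\big)+\mathcal{O}\big(R^{-6+\varepsilon}\big).
\end{equation}
\end{theorem}

\begin{corollary}\label{He}
The helium atom satisfies both assumptions. The helium crystal is therefore diamagnetic for all large $R$, and
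$\mathcal{X}_R=-\frac{1}{6R^3}\langle\Phi,(|x_1|^2+|x_2|^2)\Phi\rangle+\mathcal{O}(R^{-6+\varepsilon})$.
\end{corollary}

\begin{remark}[Connection with independent electrons]
If the repulsion is dropped and $\Phi$ is a Slater determinant, then \eqref{LV} reduces to the two contributions of \cite[Thm. 1.1]{Sa}. Here the repulsion has its physical strength, both inside the molecules and between them.
\end{remark}

\begin{remark}[The remainder]
No symmetry of the molecule is required, and it may carry a permanent electric dipole. In that case one expects a correction of order $R^{-6}$ in \eqref{asym}. We do not prove a lower bound on the remainder.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{main}.}

\begin{itemize}\item Outline of the proof of (i) and (ii).\end{itemize}

\noindent\textit{Step 1: A gas of neutral polymers.} The sine-Gordon transformation \cite{FP,BM} replaces the long-range part of the Coulomb force by an imaginary Gaussian potential, white in time. A gauge transformation turns this potential into a field $\theta$ which is square integrable in time. At fixed $\theta$ we expand around the product of molecular ground states, in the spirit of \cite{Gi,BKU,DFF}. Electrons which stay near a molecule are treated by operator estimates, and the others by Brownian estimates. The repulsion involving the latter is never expanded, and only its sign matters.

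\noindent\textit{Step 2: Integration over $\theta$.} We follow the strategy of \cite{BY,DH}, in which the marginal quadratic term is moved into the Gaussian measure at each scale, with finite-range covariances as in \cite{BGM,BT}. The quantum problem has three additional features. The marginal coupling is a frequency-dependent dielectric tensor, which is handled by Lemma \ref{gauss}. The blocks become longer in time while the field stays rough in time, which is handled by Lemma \ref{fluct}. Finally, the polymer activities are complex, whereas only a real tensor can be moved into the measure. Lemma \ref{ward} obtains the required reality from self-adjointness.

\noindent\textit{Step 3: Regularity in $b$.} Each polymer is neutral, so its activity is gauge invariant and smooth in $b$. At each scale, a derivative in $b$ costs a factor independent of the scale ratio $L$, while the contribution to the energy density decreases by $L^{-3}$.

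\begin{itemize}\item Outline of the proof of (iii).\end{itemize}

Once the derivatives are bounded uniformly in $R$, a variational estimate on the energy can be differentiated by interpolation.

\subsection{Discussion on the assumptions.}

Assumption $(\mathscr{A}_{\mathrm{nd}})$ is the closed-shell condition. It forces total spin zero, so $Z$ is even. Assumption $(\mathscr{A}_{\mathrm{c}})$ ensures that moving electrons between infinitely distant molecules costs energy. Conditions of this kind appear in \cite{AS,An}. Both assumptions concern a single molecule.

\pf{ of Corollary \ref{He}} For two electrons, the ground state is a unique positive function times the spin singlet, see \cite[Sec. XIII.12]{RS}. This gives $(\mathscr{A}_{\mathrm{nd}})$. It also shows that $\Phi$ is rotation invariant, whence the stated form of \eqref{LV}.

For $(\mathscr{A}_{\mathrm{c}})$ we use Bazley's method \cite{Ba}. Let $\pi$ project on the $1s$ orbital of charge $2$. The one-body operator is at least $-\frac12-\frac32\pi$. In the state $1s\otimes1s$ one has $\langle|x_1-x_2|\rangle\leq\langle|x_1-x_2|^2\rangle^{1/2}=\sqrt{3/2}$. The Cauchy--Schwarz inequality then gives $|x_1-x_2|^{-1}\geq0.816\,\pi\otimes\pi$. At most two electrons occupy the orbital, so $E_N\geq-3.184-\frac12(N-2)$. Moreover $E_0=0$ and $E_1=-2$, and the usual product trial state gives $E_2\leq-(27/16)^2<-2.847$. Thus $(\mathscr{A}_{\mathrm{c}})$ holds with $\mu=-0.84$. \qed

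\subsection{Some open problems.}

Our thermodynamic limit uses periodic boundary conditions and dyadic sizes. We do not treat samples with a surface. We also do not know whether $R_p$ can be chosen independently of $p$. Open shells, where a Curie term competes with magnetic ordering, require other ideas.

\subsection{The content of the paper.}

Sec. \ref{RG} contains the renormalization group analysis, in a form which does not refer to electrons. Sec. \ref{Proof} applies it to prove Theorem \ref{main}. The technical results of both sections are proved in Sec. \ref{App}.

\section{A renormalization group for time-dependent neutral polymers.}\label{RG}

\subsection{Definitions and statement.}

Fix $\ell:=2^{11}$ and a smooth radial probability density $\sigma$ on $\R^3$ supported in $|x|\leq\frac1{100}$. We choose further parameters in the order
\begin{equation*}
L,\quad A,\quad\lambda,\quad\kappa^{-1},\quad h,\quad\epsilon^{-1},
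\end{equation*}
each one large in terms of $p$ and the preceding ones. $L$ and $A$ are powers of two, larger than $\ell$. In this section and in Sec. \ref{App1}, $C$ denotes an absolute constant, and $C'$ a constant depending only on $L,A,\lambda$.

Let $n$ be a large power of two. Define $J$ by $A\leq nL^{-J}<AL$, and set $m:=A\ell^J$. For $0\leq j\leq J$ put:
\begin{equation*}
n_j:=nL^{-j},\qquad\T_j:=(\R/m\Z)\times(\R/n_j\Z)^3,\qquad h_j:=h\ell^{j/2},\qquad\kappa_j:=(2-2^{-j})\kappa.
\end{equation*}
A \textit{block} of level $j$ is a translate of $[0,\ell^j]\times[0,1]^3$ by $\ell^j\Z\times\Z^3$. A \textit{polymer} $X$ is a connected union of blocks, and $|X|$ is their number. It is \textit{small} if $|X|\leq64$. It is \textit{local} if it fits in a box whose sides are half the periods of $\T_j$. Small polymers are local. Let $\mathsf{B}_j:=[-\ell^j,\ell^j]\times[-1,1]^3$ and $X^a:=X+a\mathsf{B}_j$.

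A \textit{field} is an element $\theta(t,x)$ of $L^2_tH^5_x(\T_j)$, and $\nabla$ always acts on $x$. With $B$ running over the blocks, set:
\begin{equation*}
\|\theta\|_U^2:=\sum_{s=0}^5\int_U|\nabla^s\theta|^2,\qquad[\theta]_U^2:=\sum_{s=1}^5\int_U|\nabla^s\theta|^2,\qquad|\theta|_j:=\max_B\|\theta\|_B.
\end{equation*}
An \textit{activity} $K$ of level $j$ assigns to each polymer a holomorphic function $K(X,\theta)$ on $\{|\Im\theta|_j<h_j\}$ which depends only on $\theta$ in $X^{1/4}$. On local polymers we require two properties:
\begin{itemize}
\item[(a)] $K$ is covariant under the translations of the block lattice.
\item[(b)] $K(X,\theta+c)=K(X,\theta)$ for every real function $c$ of $t$ alone.
\end{itemize}
Below, $\varphi$ always denotes a real field and $\psi$ a complex one. Define:
\begin{gather*}
\|K(X)\|_j:=\sup_{|\psi|_j<h_j,\ \varphi}\frac{|K(X,\psi+\varphi)|}{\mathcal{G}_j(X,\varphi)},\qquad\mathcal{G}_j(X,\varphi):=\exp\big(\kappa_j[\varphi]^2_{X^{1/4}}\big),\\
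\|K\|_j:=\max_B\sum_{X\supset B}A^{|X|}\|K(X)\|_j,\qquad\Xi_K(\theta):=\sum_{\{X_i\}\ \mathrm{disjoint}}\ \prod_iK(X_i,\theta).
\end{gather*}

Let $d(\omega):=1+\omega^2/\lambda^2$. Let $\mathcal{J}$ be the orthogonal map on real fields which turns $\phi=\theta+\lambda^{-1}\partial_t\theta$ into $-\phi(-t,x)$. We call $K$ \textit{Hamiltonian} if, on real fields:
\begin{itemize}
\item[(H1)] $\Xi_K$ is invariant under all time translations.
\item[(H2)] $\overline{\Xi_K}$ is a constant multiple of $\Xi_K\circ\mathcal{J}$.
\item[(H3)] $\Xi_K(\theta+c)$ is periodic in the constant $c\in\R$, with a fixed period, and its mean $\langle\Xi_K\rangle(\theta)$ is unchanged when a real function of $t$ is added to $\theta$.
\end{itemize}

A centred real Gaussian field on $\T_j$ has \textit{symbol} $\mathsf{C}$ if its covariance is $(mn_j^3)^{-1}\sum_{k,\omega}\mathsf{C}(k,\omega)\e^{i(\omega t+k\cdot x)}$, summed over the dual lattice. Symbols of the form $M^2/D$ are set to zero at $k=0$. Let $\E_0$ be the expectation on $\T_0$ with symbol $M_0^2/D_0$, where:
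\begin{equation*}
M_0:=\hat\sigma(k),\qquad D_0:=|k|^2d(\omega).
\end{equation*}

\begin{theorem}\label{thRG}
Given $p$, the parameters can be chosen so that the following holds. Let $I\subset[-\frac14,\frac14]$ be a compact interval with non-empty interior, let $\beta_0>0$, and let $\mathbb{B}_n:=I\cap\beta_0n^{-2}\Z$. For large $n$ and $b\in\mathbb{B}_n$, let $K^{(n)}(b)$ be a Hamiltonian activity on $\T_0$ of norm at most $\epsilon$. Assume that:
\begin{itemize}
\item on local polymers, $K^{(n)}(b)$ agrees with an $n$-independent family $K(b)$ on $\R^4$, which is of class $\mathcal{C}^p$ in $b\in I$ and obeys $\|\partial_b^sK(b)\|_0\leq\epsilon$ for $s\leq p$;
\item the norm of the non-local part of $K^{(n)}(b)$ tends to zero, uniformly in $b$.
\end{itemize}
Set $f_n(b):=(mn^3)^{-1}\ln|\E_0\langle\Xi_{K^{(n)}(b)}\rangle|$. Then there is $f\in W^{p,\infty}(I)$ with $\max_{\mathbb{B}_n}|f_n-f|\to0$. Moreover, $\|f^{(p)}\|_\infty$ is bounded by a constant depending only on $p$.
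\end{theorem}

\subsection{The Gaussian measures.}

A \textit{counterterm} of level $j$ is a symmetric $3\times3$ matrix $\alpha(\omega)$ of real even Fourier multipliers in time. We require that its entries have norm at most $\epsilon h_j^{-2}$ and kernels supported in $|t|\leq65\ell^j$. Fields on $\T_{j+1}$ are mapped to fields on $\T_j$ by:
\begin{equation*}
(S\theta)(t,x):=L^{-1/2}\theta(t,x/L).
\end{equation*}
This scaling preserves the form $\langle\nabla\theta,\alpha\nabla\theta\rangle:=\int\nabla\theta\cdot\alpha\nabla\theta$.

Multiply $\frac\lambda2\e^{-\lambda|t|}$ by a fixed even smooth cutoff, equal to $1$ near $0$ and supported in $|t|\leq\frac1{50}$. Let $g(\omega)$ be the Fourier transform of the product. For $\lambda$ large, $|gd-1|\leq\frac18L^{-10}$. Put $G:=g(\omega)(1-\hat\sigma(k)^2)/|k|^2$. Then $0\leq G\leq C/d$, and by Newton's theorem the kernel of $G$ is supported in $|t|,|x|\leq\frac1{50}$. Given counterterms $\alpha_0,\alpha_1,\dots$, define recursively:
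\begin{gather*}
\tilde M_j(k,\omega):=M_j(k/L,\omega),\qquad\tilde D_j(k,\omega):=L^2D_j(k/L,\omega)-\tilde M_j^2\;k\cdot\alpha_jk,\\
M_{j+1}:=\tilde M_j(1-G\tilde D_j),\qquad D_{j+1}:=\tilde D_j,\qquad\Gamma_j:=\tilde M_j^2\,G\,(2-G\tilde D_j).
\end{gather*}
All these symbols are real, even in $k$ and even in $\omega$. For $k\neq0$:
\begin{equation}\label{split}
\tilde M_j^2/\tilde D_j=\Gamma_j+M_{j+1}^2/D_{j+1}.
\end{equation}
Choose $k_0=k_0(L)$ so that $\hat\sigma^2\leq\frac12L^{-10}$ for $|k|\geq k_0$, and $|\hat\sigma(k)|\leq\varrho(k):=\min\{1,(k_0/|k|)^{10}\}$.

\begin{lemma}\label{gauss}
On the dual lattices, $|M_j|\leq\varrho$ and $|D_j/(|k|^2d)-1|\leq\epsilon$. The kernel of $\Gamma_j$ is supported in $\frac14\mathsf{B}_{j+1}$, and:
\begin{equation}\label{Gam}
0\leq\Gamma_j\leq C'(1+|k|)^{-20}/d(\omega).
\end{equation}
\end{lemma}

\pf{} We argue by induction. Each step changes $D_j/(|k|^2d)$ by at most $3\epsilon h_j^{-2}$, and the sum of these numbers is below $\epsilon$. Hence $|1-g\tilde D_j/|k|^2|\leq\frac12L^{-10}$. Since
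\begin{equation*}
1-G\tilde D_j=\hat\sigma^2+(1-\hat\sigma^2)\big(1-g\tilde D_j/|k|^2\big),
\end{equation*}
we get $|1-G\tilde D_j|\leq1$ everywhere, and $|1-G\tilde D_j|\leq L^{-10}$ for $|k|\geq k_0$. As $\varrho(k/L)\leq L^{10}\varrho(k)$, this gives $|M_{j+1}|\leq\varrho$ and \eqref{Gam}.

Suppose that the kernels of $M_j,D_j$ are supported in $\mathsf{B}_j$. Then those of $\tilde M_j,\tilde D_j$ are supported in $\frac{67}{\ell}\mathsf{B}_{j+1}\subset\frac1{30}\mathsf{B}_{j+1}$. Supports add under convolution. So the kernels of $M_{j+1}$, $D_{j+1}$ and $\Gamma_j$ are supported in $\frac14\mathsf{B}_{j+1}$. \qed

\medskip
Let $\E_j$ and $\tilde\E_j$ be the expectations with symbols $M_j^2/D_j$ on $\T_j$ and $\tilde M_j^2/\tilde D_j$ on $\T_{j+1}$. If $\Xi(S\theta)=\e^{\frac12\langle\nabla\theta,\alpha_j\nabla\theta\rangle}\Xi'(\theta)$, then:
\begin{equation}\label{norma}
\E_j\Xi=\e^{mn^3\mathfrak{g}_j}\,\tilde\E_j\Xi',\qquad\mathfrak{g}_j:=-\frac1{2mn^3}\sum_{k\neq0,\,\omega}\ln\Big(1-\frac{M_j^2\;k\cdot\alpha_jk}{D_j}\Big).
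\end{equation}
The summand is bounded by $\varrho^2/d$, so $|\mathfrak{g}_j|\leq C'L^{-3j}$.

\subsection{One renormalization step.}

Let $X$ be small and let $X^*$ be the smallest box containing $X^1$. Functions on $X^*$ are regarded as fields by means of a cutoff equal to $1$ on $X^{1/4}$. Choose a unit cube $Q_X$ in the spatial projection of $X$, covariantly under translations, and measure $x$ from its centre. Put:
\begin{gather*}
\Pi^y\theta:=x\cdot\nabla\theta(t,y),\qquad\Pi\theta:=\int_{Q_X}\Big(x\cdot\nabla\theta(t,y)+\frac12x\cdot\nabla^2\theta(t,y)x\Big)\dd y,\\
F(X,\theta):=K(X,0)+K'(X,0)\Pi\theta+\frac12\int_{Q_X}K''(X,0)(\Pi^y\theta,\Pi^y\theta)\,\dd y.
\end{gather*}
Here primes denote derivatives in the field. When we sum over the spatial translates of $X$, the linear terms cancel, because $\nabla\theta$ and $\nabla^2\theta$ have spatial mean zero. Therefore:
\begin{equation}\label{sumF}
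\sum_{X\ \mathrm{small}}F(X,\theta)=c(K)|\T_j|+\frac12\langle\nabla\theta,q(K)\nabla\theta\rangle.
\end{equation}
In \eqref{sumF}, $q(K)$ is a $3\times3$ matrix of bounded complex bilinear forms on $L^2_t$, of range at most $65\ell^j$. Its antisymmetric part drops out by integration by parts. So we take the matrix and each of its entries to be symmetric. Both $c$ and $q$ are linear in $K$, and Cauchy's estimates give:
\begin{equation}\label{cq}
|c(K)|\leq\|K\|_j,\qquad\|q(K)\|\leq CA^{-1}h_j^{-2}\|K\|_j.
\end{equation}
Let $\alpha(K)$ be the real part of the average of $q(K)$ over all time translations. It is a counterterm whenever $\|K\|_j\leq2\epsilon$.

\begin{proposition}\label{step}
Let $j<J$, let $\alpha_0,\dots,\alpha_j$ be any counterterms, and let $\zeta$ be the Gaussian field with symbol $\Gamma_j$. For $\|K\|_j\leq2\epsilon$ set:
\begin{equation*}
\Xi^\#(\theta):=\e^{-c(K)|\T_j|-\frac12\langle\nabla\theta,\alpha_j\nabla\theta\rangle}\,\Xi_K(S\theta).
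\end{equation*}
There is an activity $K_+$ of level $j+1$ with $\Xi_{K_+}(\theta)=\E\,\Xi^\#(\theta+\zeta)$, and:\\
$\mathrm{(i)}$. The map $K\mapsto K_+$ is holomorphic, and Lipschitz with an absolute constant $C_*\geq2$.\\
$\mathrm{(ii)}$. If $K$ is Hamiltonian, so is $K_+$. If in addition $\alpha_j=\alpha(K)$, then $\|K_+\|_{j+1}\leq\epsilon$.\\
$\mathrm{(iii)}$. If $j=J-1$, then $|\tilde\E_j\,\Xi^\#(\cdot+c)-1|\leq\frac12$ for all $c\in\R$.
\end{proposition}

The proof uses three lemmas, which are proved in Sec. \ref{App1}. Identify $\T_j$ with $\T_{j+1}$ through $x\mapsto x/L$. Let $\bar X$ be the union of the blocks of level $j+1$ which contain a block of $X$. For a polymer $U$ and a block $B$ of level $j+1$, define:
\begin{equation*}
\mathcal{G}^\#(U,\varphi):=\exp\int_{U^{1/8}}\Big(\kappa_{j+1}|\nabla\varphi|^2+\frac\kappa4\sum_{s=2}^5|\nabla^s\varphi|^2\Big),\qquad\varsigma_B:=h_j^{-1}[\varphi]_{B^{1/8}}.
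\end{equation*}
For a function $\Psi$ of the field in $U^{1/8}$, let $\|\Psi\|^\#_U$ be the supremum of $|\Psi(\psi+\varphi)|/\mathcal{G}^\#(U,\varphi)$ over all $\varphi$ and all $|\psi|_{j+1}<2h_{j+1}$. For such $\psi$, Sobolev's inequality gives $|S\psi|_j\leq CL^{-1/2}h_j<h_j$.

\begin{lemma}\label{contr}
Let $X$ be small, let $B\subset\bar X$, and let $\theta=\psi+\varphi$ with $|\psi|_{j+1}<2h_{j+1}$. Then $|F(X,S\theta)|\leq C(1+\varsigma_B^2)\|K(X)\|_j$, and:
\begin{equation*}
|(K-F)(X,S\theta)|\leq CL^{-7/2}\|K(X)\|_j\,\e^{\varsigma_B^2}\,\mathcal{G}_j(X,S\varphi).
\end{equation*}
\end{lemma}

\begin{lemma}\label{fluct}
If the symbol of a Gaussian field $\zeta$ on $\T_{j+1}$ obeys a bound of the form \eqref{Gam}, then:
\begin{equation*}
\E|\Psi(\psi+\varphi+\zeta)|\leq2^{|U|}\|\Psi\|^\#_U\,\mathcal{G}_{j+1}(U,\varphi)\qquad\text{for }|\psi|_{j+1}<h_{j+1}.
\end{equation*}
\end{lemma}

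\begin{lemma}\label{ward}
If $K$ is Hamiltonian and $\|K\|_j\leq2\epsilon$, then $h_j^2\|q(K)-\alpha(K)\|\leq C(A^{-2}\epsilon+A^2\epsilon^2)$.
\end{lemma}

We also use the standard \textit{tree bound}, see \cite{Br}. Suppose that objects $a$ have polymers $U_a$ as supports, and weights $u_a\geq0$ with $\max_B\sum_{U_a\supset B}u_a\e^{|U_a|}\leq\eta\leq1/C$. Consider the families of at least two objects whose supports have a connected union containing a given block. The sum of $\prod u_a$ over these families is at most $C\eta^2$. The same bound holds for the clusters of at least two polymers in the expansion of the logarithm of a polymer partition function.

\pf{ of Proposition \ref{step}} We work on the larger ball $\|K\|_j\leq3\epsilon$. For a block $B$ of level $j+1$, let $\mathcal{Q}_B(\theta):=\frac12\int_B\nabla\theta\cdot(q(K)-\alpha_j)\nabla\theta$. By \eqref{sumF}:
\begin{equation*}
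\Xi^\#(\theta)=\Xi_K(S\theta)\prod_{X\ \mathrm{small}}\e^{-F(X,S\theta)}\prod_B\e^{\mathcal{Q}_B(\theta)}.
\end{equation*}
Expand this into a sum over families of the objects
\begin{equation*}
K(X,S\theta),\qquad\e^{-F(X,S\theta)}-1,\qquad\e^{\mathcal{Q}_B(\theta)}-1,
\end{equation*}
with supports $\bar X$, $\bar X$ and $B$. The objects of the first kind must have disjoint $X$'s. Let $K^\#(U,\theta)$ be the sum of the products over the families whose supports have the connected union $U$. Then $\Xi^\#=\Xi_{K^\#}$, and $K^\#(U)$ depends only on the field in $U^{1/8}$.

Set $K_+(U,\theta):=\E K^\#(U,\theta+\zeta)$. By Lemma \ref{gauss}, the restrictions of $\zeta$ to the sets $U^{1/8}$ are independent for disjoint $U$'s. This gives $\Xi_{K_+}=\E\,\Xi^\#(\cdot+\zeta)$. Properties (a) and (b) are inherited. So are (H1)--(H3), since $\alpha_j$ and $\Gamma_j$ are real multipliers which are even in $\omega$. By Lemma \ref{fluct}:
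\begin{equation*}
\|K_+\|_{j+1}\leq\|K^\#\|^\#:=\max_B\sum_{U\supset B}(2A)^{|U|}\|K^\#(U)\|_U^\#,
\end{equation*}
and the same inequality holds for differences.

Two observations are needed to estimate $K^\#$. If the $X_i$ are disjoint with $\bar X_i\subset U$, then the $X_i^{1/4}$ are disjoint subsets of $U^{1/8}$. Also $\int|\nabla^sS\varphi|^2=L^{2-2s}\int|\nabla^s\varphi|^2$ on corresponding sets. For $h^2\geq C/\kappa$ it follows that:
\begin{equation}\label{reg}
\prod_i\mathcal{G}_j(X_i,S\varphi)\prod_{B\subset U}\e^{\varsigma_B^2}\leq\mathcal{G}^\#(U,\varphi).
\end{equation}
Next, $X$ is covered by a walk of at most $2|X|$ blocks, and any $\ell$ consecutive ones lie in at most $16$ blocks of level $j+1$. Hence $|\bar X|\leq16+32|X|/\ell\leq|X|/2$ if $X$ is not small. In all cases $|\bar X|\leq|X|$.

Write $K^\#=\mathcal{L}+\mathcal{N}$, where $F(X):=0$ for non-small $X$ and:
\begin{equation*}
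\mathcal{L}(U,\theta):=\sum_{\bar X=U}(K-F)(X,S\theta)+\mathbf{1}_{|U|=1}\mathcal{Q}_U(\theta).
\end{equation*}
A block of level $j+1$ contains $\ell L^3$ blocks of level $j$. So Lemma \ref{contr} and the two observations give:
\begin{equation}\label{lin}
\|\mathcal{L}\|^\#\leq\big(CL^{-1/2}+\ell L^3(2/A)^{32}\big)\|K\|_j+CAh_j^2\|q(K)-\alpha_j\|.
\end{equation}

To bound $\mathcal{N}$, assign each exponent $z=-F(X)$ or $z=\mathcal{Q}_B$ to one block of its support. For some $\delta=C'\epsilon$, the exponents assigned to $B$ obey $\sum|z|\leq\delta(1+\varsigma_B^2)$. We use:
\begin{equation*}
|\e^z-1|\leq\delta\,\e^{|z|/\delta},\qquad|\e^z-1-z|\leq\delta^2\e^{|z|/\delta}.
\end{equation*}
By \eqref{reg}, a family with union $U$ contributes at most $\e^{|U|}\mathcal{G}^\#(U,\varphi)\prod\epsilon_a$. Here $\epsilon_a=\|K(X)\|_j$ for an object of the first kind, and $\epsilon_a=\delta$ otherwise. The second observation gives $\sum_{U_a\supset B}\epsilon_a(2\e^2A)^{|U_a|}\leq C'\epsilon$. Apply the tree bound to the families of at least two objects, and the bound on $\e^z-1-z$ to the single objects. This yields $\|\mathcal{N}\|^\#\leq C'\epsilon^2$.

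Now $\mathcal{N}$ is holomorphic in $K$, so its Lipschitz constant on the ball of radius $2\epsilon$ is at most $C'\epsilon\leq1$. The map $\mathcal{L}$ is affine in $K$. Its linear part obeys \eqref{lin} with $\alpha_j=0$, so by \eqref{cq} its norm is at most an absolute constant. This proves (i). The bound in (ii) follows from \eqref{lin} and Lemma \ref{ward}, by the order in which $L,A,\epsilon$ are chosen.

For (iii), note that $|\T_J|\leq C'$ and that the non-zero momenta on $\T_J$ are at least $1/C'$. Hence the whole symbol $\tilde M_j^2/\tilde D_j$ obeys a bound of the form \eqref{Gam}. Apply Lemma \ref{fluct} with $U=\T_J$, $\varphi=c$ and $\Psi=\Xi^\#-1$, whose norm is at most $C'\epsilon$. \qed

\subsection{Proof of Theorem \ref{thRG}.}

Since $C_*$ is absolute, we may require $L^3\geq2C_*^p$. Start from a Hamiltonian activity $K_0$. Iterate Proposition \ref{step} with any counterterms for which $\|K_j\|_j\leq2\epsilon$ for all $j$. By (H3), the mode $k=0$ does not affect $\langle\Xi^\#\rangle$, so \eqref{split} gives $\tilde\E_j\langle\Xi^\#\rangle=\E_{j+1}\langle\Xi_{K_{j+1}}\rangle$. Fubini's theorem applies here, since $\mathcal{G}^\#(\T_{j+1},\cdot)$ is $\tilde\E_j$-integrable for small $\kappa$ by Lemma \ref{gauss}. With \eqref{norma} and Proposition \ref{step} (iii), we obtain:
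\begin{equation}\label{series}
\frac{\ln|\E_0\langle\Xi_{K_0}\rangle|}{mn^3}=\sum_{j<J}\Big\{(\ell L^3)^{-j}\,\Re c(K_j)+\mathfrak{g}_j\Big\}+\mathcal{O}\Big(\frac1{mn^3}\Big).
\end{equation}
The $j$-th term is at most $C'L^{-3j}$ in absolute value.

\textit{Convergence.} Fix $b_0\in\mathbb{B}:=\bigcup_n\mathbb{B}_n$. Take $K_0=K^{(n)}(b_0)$ and $\alpha_j=\alpha(K_j)$, so that $\|K_j\|_j\leq\epsilon$. The function $K_+(U)$ is built from the $K(X)$ with $X\subset U$, from the small polymers, and from kernels of finite range. By induction, for fixed $j$ and large $n$, the quantities $c(K_j)$, $\alpha_j$, $M_j$, $D_j$ depend only on $K(b_0)$ and not on $n$. The symbols are continuous because their kernels have compact support. So $\mathfrak{g}_j$ is a dominated Riemann sum, and it converges. By \eqref{series}, $f_n(b_0)$ has a limit $f(b_0)$.

\textit{Regularity.} Keep the counterterms of $b_0$ and vary $K_0$. By Proposition \ref{step} (i), the map $K_0\mapsto K_j$ is holomorphic and bounded by $2\epsilon$ on the ball of radius $\epsilon C_*^{-j}$ around $K^{(n)}(b_0)$. Moreover, $c(K_j)$ involves only the local part of $K_0$. Insert $K(b)$ for this local part and set $u_j(b):=(\ell L^3)^{-j}\Re c(K_j)$. This function does not depend on $n$ for large $n$. Cauchy's estimates and the chain rule give:
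\begin{equation}\label{uj}
|u_j^{(s)}(b)|\leq C_pL^{-3j}C_*^{sj}\qquad\text{for }s\leq p,\quad b\in I,\quad|b-b_0|\leq\tfrac12C_*^{-j}.
\end{equation}

Let $b\in\mathbb{B}_n$ with $|b-b_0|\leq\frac12C_*^{-N}$. For $n$ large in terms of $N$, we have $\|K^{(n)}(b)-K^{(n)}(b_0)\|_0\leq\epsilon C_*^{-N}$. Starting from $K^{(n)}(b)$, use the counterterms of $b_0$ for $j<N$, and $\alpha_j=\alpha(K_j)$ for $j\geq N$. All the norms stay below $2\epsilon$, and the $\mathfrak{g}_j$ with $j<N$ are those of $b_0$. Hence \eqref{series} gives, uniformly in such $b$:
\begin{equation}\label{comp}
\Big|f_n(b)-f_n(b_0)-\sum_{j<N}\big(u_j(b)-u_j(b_0)\big)\Big|\leq C'L^{-3N}+o(1).
\end{equation}
By \eqref{uj} with $s=1$, the $f_n$ are asymptotically equicontinuous. Thus $f$ extends continuously to $I$, and the convergence is uniform.

Finally, let $b\in\mathbb{B}\setminus\{b_0\}$, take $N$ maximal, and let $n\to\infty$ in \eqref{comp}. Expand each $u_j$ by Taylor's formula. Since $L^3\geq2C_*^p$, \eqref{uj} gives:
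\begin{equation*}
\Big|f(b)-f(b_0)-\sum_{s=1}^{p-1}\frac{(b-b_0)^s}{s!}\sum_{j\geq0}u_j^{(s)}(b_0)\Big|\leq C_p|b-b_0|^p.
\end{equation*}
So the $p$-th differences of $f$ with step $\delta$ are bounded by $C_p|\delta|^p$, first on $\mathbb{B}$ and then on $I$ by continuity. This means that $\|f^{(p)}\|_\infty\leq C_p$. \qed

\section{Proof of Theorem \ref{main}.}\label{Proof}

Fix $p$ and the parameters of Theorem \ref{thRG}. In this section and in Sec. \ref{App2}--\ref{App3}, $R$ is large. The constants $C,c>0$ may depend on these parameters and on the molecule, but not on $R$ or $n$. Set:
\begin{equation*}
\tau:=(\ln R)^2,\qquad r:=\tau^2,\qquad\gamma:=\sqrt{4\pi\tau/R}.
\end{equation*}
Thus $\e^{-c\tau}$ is smaller than any power of $R^{-1}$.

\subsection{Proof of (i) and (ii).}

\subsubsection{Splitting the Coulomb potential.}

Let $\sigma_R:=R^{-3}\sigma(\cdot/R)$, $w:=\sigma_R*\sigma_R*|x|^{-1}$ and $v:=|x|^{-1}-w$. By Newton's theorem, $0\leq v\leq|x|^{-1}$ and $v(x)=0$ for $|x|\geq R/50$. Also $0\leq w\leq C/R$ and $|w(x)-w(0)|\leq C|x|^2R^{-3}$.

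Let $\rho:=-\sum_\imath z_\imath\delta_{x_\imath}$ and $w_n:=\sigma_R*\sigma_R*V_n$. On the fermionic Fock space $\mathcal{F}$ of the torus, with $v$ periodized, define:
\begin{gather*}
H^{\mathrm{s}}:=\sum_i\frac12\big(-i\nabla_i-b\mathbf{a}(x_i)\big)^2+\sum_{\imath<\jmath}z_\imath z_\jmath v(x_\imath-x_\jmath)-\frac{w(0)}2\sum_\imath z_\imath^2,\\
W:=\frac12\iint w_n(x-y)\,\dd\rho(x)\dd\rho(y)\geq0.
\end{gather*}
We have $V_n=v+w_n-(nR)^{-3}\int v$ and $w_n(0)\to w(0)$. So in the neutral sector, $H_{R,n}(b)$ and $H^{\mathrm{s}}+W$ differ by a $b$-independent constant which is $o(n^3)$.

Let $H_N^{\mathrm{D}}(b)$ be $H_N(b)$ with Dirichlet conditions on the ball $|x|<2r$. Confining $N$ electrons to this ball in one cell, $H^{\mathrm{s}}$ gives the operator:
\begin{equation*}
H_N^{\mathrm{c}}(b):=H_N^{\mathrm{D}}(b)-\frac12\iint w(x-y)\,\dd\rho(x)\dd\rho(y),
\end{equation*}
where $\rho$ is now the charge of that cell. Let $\mathbf{1}_r$ be the indicator that all the electrons lie in $|x|<r$. The next lemma is proved in Sec. \ref{App2}.

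\begin{lemma}\label{cell}
For complex $|b|\leq r^{-2}$, $H_Z^{\mathrm{c}}(b)$ has a simple eigenvalue $\mathcal{E}(b)$, which is its ground-state energy when $b$ is real. This eigenvalue and its Riesz projection $P(b)$ are holomorphic, $\|P(b)\|\leq C$, and:
\begin{gather}
\Re\big(H_N^{\mathrm{c}}(b)-\mathcal{E}(b)\big)-\mu(N-Z)\geq c|N-Z|-C/r\qquad\text{for all }N,\label{coer}\\
\big\|\mathbf{1}_r\,\e^{-\tau(H_Z^{\mathrm{c}}(b)-\mathcal{E}(b))}-P(b)\big\|\leq C\e^{-c\tau},\label{relax}\\
\big|\mathcal{E}''(0)+\mathscr{X}_{La}+\mathscr{X}_{vV}\big|\leq Cr^6R^{-3}.\label{E2}
\end{gather}
\end{lemma}

\subsubsection{The polymer representation.}

Let $\beta:=m\tau$. For a smooth real field $\theta$ on $\T_0$, put $\tilde\theta(t,x):=\gamma\,\theta(t/\tau,x/R)$ and $\phi:=\tau^{-1}\tilde\theta+\lambda^{-1}\partial_t\tilde\theta$. A block of level $0$ corresponds to one cell during a time $\tau$. With $\mathsf{N}$ the number operator, define the trace of a time-ordered exponential:
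\begin{equation}\label{Xi}
\Xi(\theta):=\mathrm{Tr}_{\mathcal{F}}\,\mathrm{T}\exp\Big(-\int_0^\beta\Big\{H^{\mathrm{s}}-n^3\mathcal{E}(b)-\mu(\mathsf{N}-Zn^3)+i\int\phi(t,x)\,\dd\rho(x)\Big\}\dd t\Big).
\end{equation}
In the Feynman--Kac--It\^o formula \cite{Si} for \eqref{Xi}, the electron paths $\mathsf{x}$ close up into loops. We can therefore integrate $\partial_t\tilde\theta$ by parts. The field then gives each path the weight:
\begin{equation}\label{weight}
\exp\Big(-\frac i\tau\int\tilde\theta(t,\mathsf{x}_t)\,\dd t+\frac i\lambda\int\Big\{\nabla\tilde\theta(t,\mathsf{x}_t)\cdot\dd\mathsf{x}_t+\frac12\Delta\tilde\theta(t,\mathsf{x}_t)\,\dd t\Big\}\Big),
\end{equation}
and a nucleus of charge $z$ at $y$ the weight $\exp(iz\tau^{-1}\int\tilde\theta(t,y)\,\dd t)$. These weights contain no time derivative, and they define $\Xi$ for all fields. The next result is proved in Sec. \ref{App3}.

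\begin{proposition}\label{poly}
Let $R$ be large, let $n$ be large in terms of $R$, and let $b\in I_R$ be admissible. Then $\Xi=\Xi_{K^{(n)}(b)}$ for an activity of level $0$ with:
\begin{equation*}
\|K^{(n)}(b;X)\|_0\leq R^{-|X|/4},\qquad|K^{(n)}(b;X,0)|\leq(C\e^{-c\tau})^{|X|}.
\end{equation*}
On local polymers it agrees with an $n$-independent family $K(b)$, which does not depend on the boundary conditions. This family is smooth in $b\in I_R$, and $\|\partial_b^sK(b;X)\|_0\leq R^{-|X|/4}$ for $s\leq p+1$.
\end{proposition}

This activity is Hamiltonian. For smooth $\theta$, (H1) follows from the cyclicity of the trace in \eqref{Xi}, and (H2) by taking adjoints. Both extend to all real fields by continuity. Adding $c(t)$ to $\theta$ multiplies the $N$-electron term by $\exp(-i\gamma(N-Zn^3)\int c)$. Thus $\langle\Xi\rangle$ is the trace over the neutral sector, and (H3) holds.

At most $C^k$ polymers of size $k$ contain a given block. A non-local polymer has at least $\frac12\min\{m,n\}$ blocks. So all the hypotheses of Theorem \ref{thRG} hold for large $R$, with $I=I_R$ and $\beta_0=2\pi R^{-2}$.

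\subsubsection{The thermodynamic limit.}

Under $\E_0$, the covariance of $\phi$ is $\delta(t-t')w_n(x-x')$. Mollify $\theta$ in time, take the Gaussian expectation at fixed paths, and remove the mollifier by dominated convergence. This gives the sine-Gordon identity:
\begin{equation}\label{SG}
\E_0\langle\Xi\rangle=\mathrm{Tr}_{\mathsf{N}=Zn^3}\,\e^{-\beta(H^{\mathrm{s}}+W-n^3\mathcal{E}(b))}.
\end{equation}
Let $E$ be the neutral ground-state energy of $H^{\mathrm{s}}+W$. We test it with the product of the magnetically translated ground states of $H_Z^{\mathrm{c}}(b)$. In this state $H^{\mathrm{s}}$ has expectation $n^3\mathcal{E}(b)$. On its support $\rho=\mathrm{div}\,\mathbf{p}$, where $\mathbf{p}$ is a vector measure of total variation at most $Cr$ per cell. Hence $W\leq2\pi\|\sigma_R*\mathbf{p}\|_2^2\leq Cn^3r^2R^{-3}$ there, and:
\begin{equation}\label{trial}
E\leq n^3\big(\mathcal{E}(b)+Cr^2R^{-3}\big).
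\end{equation}

Dropping $W$ and the electronic repulsion leaves free fermions in a periodic Kato-class potential. With the diamagnetic inequality, this shows that $\mathrm{Tr}\,\e^{-(H^{\mathrm{s}}+W)}\leq\e^{C_Rn^3}$. Together with \eqref{trial} and $\beta\geq1$, we get:
\begin{equation*}
0\leq\ln\E_0\langle\Xi\rangle+\beta\big(E-n^3\mathcal{E}(b)\big)\leq C_Rn^3.
\end{equation*}
Since $\beta\to\infty$ with $n$, Theorem \ref{thRG} now gives (i) and (ii), with:
\begin{equation}\label{eR}
e_R(b)=\mathcal{E}(b)-\tau^{-1}f(b),\qquad\|f^{(p)}\|_\infty\leq C_p.
\end{equation}
The function $f$ depends only on the local family $K(b)$, and so not on the boundary conditions. Complex conjugation then shows that $e_R$ is even. \qed

\subsection{Proof of (iii).}

By \eqref{trial}, $f\geq-C\tau r^2R^{-3}$ on $I_R$. Since $W\geq0$, \eqref{SG} and Proposition \ref{poly} give:
\begin{equation*}
\E_0\langle\Xi\rangle\leq\Xi(0)\leq(1+C\e^{-c\tau})^{mn^3}.
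\end{equation*}
Hence $f\leq C\e^{-c\tau}$. Take $\delta:=R^{-3/p}$, so that $[-\delta,\delta]\subset I_R$. On this interval, compare $f$ with its Taylor polynomial of degree $p-1$. All norms on such polynomials are equivalent, so:
\begin{equation*}
|f''(0)|\leq C\big(\delta^{-2}\|f\|_\infty+\delta^{p-2}\|f^{(p)}\|_\infty\big)\leq C\tau r^2R^{-3+6/p}.
\end{equation*}
The function $e_R$ does not depend on $p$. Choosing $p>6/\varepsilon$, we obtain \eqref{asym} from \eqref{eR} and \eqref{E2}. \qed

\section{Appendix.}\label{App}

\subsection{Proof of Lemmas \ref{contr}--\ref{ward}.}\label{App1}

\pf{ of Lemma \ref{contr}} Let $\varsigma:=1+\varsigma_B$, so that $[\theta]_{B^{1/8}}\leq Ch_j\varsigma$. The box $X^*$ lies in $B^{1/8}$, and in the coordinates of $\T_{j+1}$ its spatial volume is at most $CL^{-3}$. Use $H^2\subset L^\infty$ for $s\leq3$, $H^1\subset L^6$ for $s=4$, and scaling alone for $s=5$. This gives:
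\begin{equation*}
\|\nabla^sS\theta\|_{L^2(X^*)}\leq CL^{-\frac12-\min\{s,3\}}h_j\varsigma,\qquad1\leq s\leq5.
\end{equation*}
Let $c(t)$ be the mean of $S\theta$ over $Q_X$, and let $\xi:=S\theta-c$. The map $\Pi$ reproduces quadratic polynomials in $x$ up to constants. By Poincar\'e's inequality, for a suitable $c'(t)$:
\begin{equation}\label{poinc}
\begin{gathered}
\|\xi\|_{X^*}\leq CL^{-3/2}h_j\varsigma,\qquad\|\xi-\Pi\xi-c'\|_{X^*}\leq CL^{-7/2}h_j\varsigma,\\
\Big(\int_{Q_X}\|\xi-\Pi^y\xi\|^2_{X^*}\,\dd y\Big)^{1/2}\leq CL^{-5/2}h_j\varsigma.
\end{gathered}
\end{equation}
Cauchy's estimates give $|F(X,S\theta)|\leq C(1+L^{-3}\varsigma^2)\|K(X)\|_j$, which implies the first claim.

Since $|\Im c|_j\leq CL^{-1/2}h_j$, property (b) and analytic continuation give $K(X,S\theta)=K(X,\xi)$. Property (b) also gives $K'(X,0)c'=0$. Suppose first that $L^{-3/2}\varsigma$ is below a small absolute constant. Then, after the cutoff, $|\xi|_j\leq h_j/2$. Taylor's formula at $0$ and \eqref{poinc} yield:
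\begin{equation*}
|(K-F)(X,S\theta)|\leq C\big(L^{-7/2}\varsigma+L^{-4}\varsigma^2+L^{-9/2}\varsigma^3\big)\|K(X)\|_j.
\end{equation*}
Otherwise $1+L^{-3}\varsigma^2\leq CL^{-9/2}\varsigma^3$. We then bound $F$ as above, and $|K(X,S\theta)|$ by $\|K(X)\|_j\mathcal{G}_j(X,S\varphi)$. In both cases $\varsigma^3\leq C\e^{\varsigma_B^2}$ finishes the proof. \qed

\pf{ of Lemma \ref{fluct}} Put $T:=\ell^{j+1}$, and let $Y$ be a set of blocks. By \eqref{Gam}, the covariance of $\zeta$ for the Hilbert norm $(\sum_{B\in Y}\|\cdot\|^2_{B^{1/4}})^{1/2}$ has operator norm at most $C'$ and trace at most $C'T|Y|$. Therefore:
\begin{equation}\label{expm}
\E\exp\Big(\frac1{C'}\sum_{B\in Y}\|\zeta\|^2_{B^{1/4}}\Big)\leq\e^{T|Y|}.
\end{equation}
Let $\{\eta_B\}$ be a partition of unity, sharp in $t$ and smooth in $x$, with $\eta_B$ supported in $B^{1/4}$. At most $81|U|$ blocks meet $U$. Call such a block \textit{bad} if $\|\zeta\|_{B^{1/4}}>h_{j+1}/C$. For a suitable $C$, the sum of $\eta_B\zeta$ over those which are not bad has $|\cdot|_{j+1}\leq h_{j+1}$. We add this sum to $\psi$. With $\xi_Y:=\sum_{B\in Y}\eta_B\zeta$, we get:
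\begin{equation*}
\E|\Psi(\psi+\varphi+\zeta)|\leq\|\Psi\|_U^\#\sum_Y\E\big[\mathbf{1}_{\{Y\text{ is the bad set}\}}\,\mathcal{G}^\#(U,\varphi+\xi_Y)\big].
\end{equation*}

Mollify the indicator of $U^{3/16}$ in $x$ to obtain a function $0\leq\vartheta\leq1$, equal to $1$ on $U^{1/8}$ and supported in $U^{1/4}$. Its second derivatives are bounded, so $|\nabla\vartheta|^2\leq C(1-\vartheta)$. An integration by parts gives:
\begin{equation*}
\ln\mathcal{G}^\#(U,\varphi+\xi_Y)\leq\kappa_{j+1}\int\vartheta|\nabla\varphi|^2+\frac\kappa2\sum_{s=2}^5\int_{U^{1/4}}|\nabla^s\varphi|^2-2\kappa_{j+1}\int\xi_Y\,\mathrm{div}(\vartheta\nabla\varphi)+2\kappa\|\xi_Y\|^2_{\T_{j+1}}.
\end{equation*}
For fixed $Y$, the third term is a centred Gaussian variable with variance at most:
\begin{equation*}
C'\kappa^2\int_{U^{1/4}}\big((1-\vartheta)|\nabla\varphi|^2+|\nabla^2\varphi|^2\big).
\end{equation*}
Apply H\"older's inequality with exponents $3,3,3$ to the indicator and to the exponentials of the last two terms. For small $\kappa$, the factors containing $\varphi$ combine to at most $\mathcal{G}_{j+1}(U,\varphi)$. By \eqref{expm} and $h_{j+1}^2=h^2T$, the two other factors give at most $\exp(-(h^2/C'-1)T|Y|)$. For large $h$, the sum over $Y$ is at most $(1+\e^{1-h^2/C'})^{81|U|}\leq2^{|U|}$. \qed

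\pf{ of Lemma \ref{ward}} For $|\psi|_j<h_j$, the cluster expansion and the tree bound give:
\begin{equation*}
\ln\Xi_K(\psi)=\sum_{X\ \mathrm{small}}K(X,\psi)+\sum_X\mathcal{V}(X,\psi),\qquad\max_B\sum_{X\supset B}\sup_\psi|\mathcal{V}(X,\psi)|\leq C(A^{-64}\epsilon+\epsilon^2).
\end{equation*}
Here $\mathcal{V}(X)$ is holomorphic and depends only on the field in $X^{1/4}$. Let $\mathbf{e}$ be a coordinate vector or a sum of two, and let $k:=2\pi\mathbf{e}/A$. This momentum belongs to the dual lattice. For real $u\in L^2_t$, put $\xi:=u(t)\cos(k\cdot x)$ and:
\begin{equation*}
\mathcal{B}(u):=2n_j^{-3}(\ln\Xi_K)''(0)(\xi,\xi).
\end{equation*}
By (H1), $\mathcal{B}(u)$ depends only on the numbers $|\hat u(\omega)|$. The map $\mathcal{J}$ preserves them. So (H2) gives $\overline{\mathcal{B}(u)}=\mathcal{B}(\mathcal{J}u)=\mathcal{B}(u)$, and $\mathcal{B}$ is real.

By Cauchy's estimates, the terms $\mathcal{V}$ contribute at most $Ch_j^{-2}(A^{-64}\epsilon+\epsilon^2)\|u\|^2$ to $\mathcal{B}(u)$. Now let $X$ be small. On $X^*$, and up to functions of $t$, the field $\xi$ is of order $|k||u|$ and $\xi-\Pi^y\xi$ is of order $|k|^2|u|$, together with their derivatives. So replacing $K$ by $F$ on the small polymers changes $\mathcal{B}(u)$ by at most $Ch_j^{-2}A^{-1}\epsilon|k|^3\|u\|^2$. By \eqref{sumF}, the terms $F$ contribute $\langle u,(k\cdot q(K)k)u\rangle$. Hence:
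\begin{equation*}
\big|\langle u,(\mathbf{e}\cdot q(K)\mathbf{e})u\rangle-(A/2\pi)^2\mathcal{B}(u)\big|\leq Ch_j^{-2}(A^{-2}\epsilon+A^2\epsilon^2)\|u\|^2.
\end{equation*}
Averaging over time translations and taking the real part leave $\mathcal{B}$ unchanged. So the same bound holds with $\alpha(K)$ in place of $q(K)$. Subtract the two bounds and polarize in $u$ and $\mathbf{e}$. \qed

\subsection{Proof of Lemma \ref{cell}.}\label{App2}

The difference $H_N^{\mathrm{c}}-H_N^{\mathrm{D}}$ has norm at most $C(N+1)^2/R$. For $N=Z$ the total charge vanishes, and the norm is at most $Cr^2R^{-3}$.

Let $b=0$ first. Drop the repulsion and use $v\leq|x|^{-1}$. The eigenvalues of $-\frac12\Delta-\sum_az_a|x-y_a|^{-1}$ tend to $0$, so the Pauli principle gives $H_N^{\mathrm{c}}(0)\geq-C-\frac12|\mu|N$. We use this for large $N$, and $(\mathscr{A}_{\mathrm{c}})$ for the finitely many other values. The result is:
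\begin{equation}\label{coer0}
H_N^{\mathrm{c}}(0)-E_Z-\mu(N-Z)\geq c|N-Z|-C/R.
\end{equation}
The state $\Phi$ decays exponentially \cite{CT}. By the min-max principle, $H_Z^{\mathrm{c}}(0)$ therefore has a simple lowest eigenvalue $E_Z+\mathcal{O}(r^2R^{-3})$. The gap above it is at least $c$, and the eigenvector tends to $\Phi$ as $R\to\infty$.

For $|b|\leq r^{-2}$ we have $|b\mathbf{a}|\leq1/r$ on the ball. Hence the form $H_N^{\mathrm{c}}(b)-H_N^{\mathrm{c}}(0)$ is bounded in modulus by $Cr^{-1}(H_N^{\mathrm{c}}(0)+C(N+1))$. Perturbation theory for sectorial forms \cite[Chap. VI--VII]{Ka} gives $\mathcal{E}(b)=E_Z+\mathcal{O}(1/r)$ and $P(b)=P(0)+\mathcal{O}(1/r)$, both holomorphic. With \eqref{coer0}, this proves \eqref{coer}. The Dunford integral around the rest of the spectrum gives \eqref{relax} without the factor $\mathbf{1}_r$.

Conjugation by $\e^{a\langle x\rangle}$, with $x\in\R^{3Z}$ and $a>0$ small and fixed, is another small form perturbation. So $\|\e^{a\langle x\rangle}P(b)\e^{-a\langle x\rangle}\|\leq C$. As $P(b)$ has rank one and is close to $|\Phi\rangle\langle\Phi|$, it follows that $\|\e^{a\langle x\rangle}P(b)\|\leq C$. Hence $\|(1-\mathbf{1}_r)P(b)\|\leq C\e^{-ar}$, which completes \eqref{relax}.

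Finally, $H_Z(b)=H_Z(0)-\frac b2\mathsf{L}_3+\frac{b^2}8\sum_i(x_{i,1}^2+x_{i,2}^2)$. By the same conjugation argument, the Rayleigh--Schr\"odinger vectors $\Phi_1,\Phi_2$ and their gradients decay exponentially. Cut off $\Phi+b\Phi_1+b^2\Phi_2$ at distance $r$ and use it as a quasimode. For real $|b|\leq r^{-2}$, the lowest eigenvalue of $H_Z^{\mathrm{D}}(b)$ then obeys:
\begin{equation*}
\mathcal{E}^{\mathrm{D}}(b)=E_Z-\tfrac12(\mathscr{X}_{La}+\mathscr{X}_{vV})b^2+\mathcal{O}(|b|^3+\e^{-cr}).
\end{equation*}
By Cauchy's estimates, the third derivative of $\mathcal{E}^{\mathrm{D}}$ is $\mathcal{O}(r^6)$ near $0$. A second difference with step $\e^{-cr/3}$ gives $(\mathcal{E}^{\mathrm{D}})''(0)=-\mathscr{X}_{La}-\mathscr{X}_{vV}+\mathcal{O}(r^6\e^{-cr/3})$. Moreover, $|\mathcal{E}-\mathcal{E}^{\mathrm{D}}|\leq Cr^2R^{-3}$ on the complex disc. Cauchy's estimates now give \eqref{E2}. \qed

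\subsection{Proof of Proposition \ref{poly}.}\label{App3}

Let $\theta=\psi+\varphi$ with $|\psi|_0<h$. We have $\Xi=\mathrm{Tr}\,\mathcal{T}_1\cdots\mathcal{T}_m$, where $\mathcal{T}_k$ is the Feynman--Kac operator of the $k$-th time interval of length $\tau$, with the weights \eqref{weight}. These weights are holomorphic in $\theta$. The bounds below are locally uniform, so all the operators and activities are holomorphic too.

\medskip\noindent\textit{Step 1: Bound and stray paths.} Call a path on this interval \textit{bound} if it starts within distance $r$ of the centre of a cell and stays within distance $2r$ of it. Otherwise call it \textit{stray}. For a stray path, let $Y(\mathsf{x})$ be the connected set of the cells within distance $R/50$ of it.

The space $\mathcal{F}$ is the graded tensor product of the Fock spaces of the cells $Q$. Sort the path configurations by the union $Y$ of the sets $Y(\mathsf{x})$. Since $v$ has range $R/50$:
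\begin{equation}\label{Tdec}
\mathcal{T}_k=\sum_Y\mathcal{T}_k(Y)\otimes\bigotimes_{Q\notin Y}U_{k,Q}.
\end{equation}
Here $U_{k,Q}$ contains only the bound paths of $Q$, and $\mathcal{T}_k(Y)$ factorizes over the connected components of $Y$. Each cell carries its own scalar factors, namely $\e^{\tau(\mathcal{E}(b)-\mu Z)}$ and those of its nuclei. All these operators conserve the number of electrons.

\medskip\noindent\textit{Step 2: The bound paths.} Let $\tilde U$ be $U_{k,Q}$ with an arbitrary non-negative time-dependent one-body potential added. On $N$ electrons, it is $\mathbf{1}_r$ times a propagator. The generator is $H_N^{\mathrm{c}}(b)-\mathcal{E}(b)-\mu(N-Z)$, modified by that potential, by the scalar potential $i\tilde\theta/\tau$, and by a vector potential $\pm\nabla\tilde\theta/\lambda$.

At each fixed time, the real part of this vector potential is a gradient, so it does not change the numerical range. An imaginary vector potential $i\mathbf{A}$ lowers the real part of the one-body kinetic energy by $\frac12|\mathbf{A}|^2$. By Sobolev's inequality:
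\begin{equation}\label{imag}
\int\sup_{x\in Q}|\nabla^s\Im\tilde\theta(t,x)|^2\,\dd t\leq C\tau\gamma^2R^{-2s},\qquad s=0,1,2.
\end{equation}
With \eqref{coer}, we obtain:
\begin{equation}\label{Ub}
\|\tilde U\|_{N\ \mathrm{electrons}}\leq C2^N\e^{-c\tau|N-Z|}.
\end{equation}
This is first proved for smooth fields and bounded added potentials. It then extends by approximation in the Feynman--Kac formula.

On $Z$ electrons, $U_{k,Q}$ is unchanged when a function of $t$ is added to $\theta$. Let $B$ be the block $(k,Q)$. By Poincar\'e's inequality and the preceding argument, the entire function $z\mapsto U_{k,Q}(z\theta)$ is bounded by $C$ for $|z|\gamma[\theta]_B\leq1$. Use the Schwarz lemma if $\gamma[\theta]_B\leq1$, and \eqref{Ub} otherwise. With \eqref{relax}, and with \eqref{Ub} for $N\neq Z$, we get:
\begin{equation}\label{UP}
\|U_{k,Q}-P_Q\|\leq C\e^{-c\tau}+C\gamma[\theta]_B\leq C\gamma\,\e^{\kappa[\varphi]_B^2}.
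\end{equation}
Here $P_Q$ is the magnetic translate of $P(b)$.

\medskip\noindent\textit{Step 3: The stray paths.} We claim that:
\begin{equation}\label{TY}
\|\mathcal{T}_k(Y)\|\leq(C\e^{-c\tau})^{|Y|}.
\end{equation}
Let $\mathsf{m}(\mathsf{x})$ be the modulus of the one-body weight of a path, and let $c_1:=|\mu|/16$. With $\E_x$ the Wiener expectation, define:
\begin{equation*}
(\mathsf{k}f)(x):=\E_x\big[\mathbf{1}_{\mathrm{stray}}\,\mathsf{m}(\mathsf{x})\,\e^{c_1\tau|Y(\mathsf{x})|}f(\mathsf{x}_\tau)\big].
\end{equation*}
Among $N$ electrons, there are at most $2^s2^{N-s}$ ways to choose $s$ stray ones. Fix their paths. The wave function is still antisymmetric in the other $N-s$ variables. The stray electrons repel the bound ones, so the bound paths act as a tensor product of operators $\tilde U$. By \eqref{Ub}, its norm is at most $C^{|Y|}2^{-(N-s)}$. The repulsion between stray paths gives a factor at most $1$, and $|Y|\leq\sum|Y(\mathsf{x})|$. Therefore, for $Y\neq\emptyset$:
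\begin{equation*}
\|\mathcal{T}_k(Y)\|\leq C^{|Y|}\e^{-c_1\tau|Y|}\sum_{s\geq1}(2\|\mathsf{k}\|)^s.
\end{equation*}
It remains to show that $\|\mathsf{k}\|\leq\frac14$. By the Cauchy--Schwarz inequality:
\begin{equation}\label{kk}
\|\mathsf{k}\|^2\leq\sup_x\E_x\big[\mathbf{1}_{\mathrm{stray}}\,\mathsf{m}^2\,\e^{2c_1\tau|Y(\mathsf{x})|}\big].
\end{equation}

Let $\nu$ count the successive displacements of the path by $r/2$. Then $|Y(\mathsf{x})|\leq8(\nu+1)$. Since $r^2/\tau=\tau^3$, the strong Markov property gives $\mathbb{P}(\nu\geq l)\leq(C\e^{-c\tau^3})^l$. Let $-u$ be the potential of the nuclei in $H^{\mathrm{s}}$. By Khas'minskii's lemma \cite{Si}, $\E_x\e^{8\int u}\leq\e^{C\tau}$. Let $\mathsf{M}$ be the It\^o integral in $\ln\mathsf{m}$. Summing \eqref{imag} over the visited cells gives, for large $R$:
\begin{equation*}
\mathsf{m}^2\leq\e^{2\mu\tau+2\int u+\nu+1}\,\mathcal{M}^{1/2},\qquad\mathcal{M}:=\e^{4\mathsf{M}-8\langle\mathsf{M}\rangle},\qquad\E_x\mathcal{M}\leq1.
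\end{equation*}
A stray path with $\nu=0$ stays at distance at least $r/2$ from all the centres, so $u\leq C/r$ along it. These paths contribute at most $C\e^{\mu\tau}$ to \eqref{kk}. By H\"older's inequality with exponents $2,4,4$, the paths with $\nu\geq1$ contribute at most $\e^{C\tau-c\tau^3}$. This proves \eqref{TY}.

We also need a crude Hilbert--Schmidt bound. Since $v\geq1$ near $0$, the repulsion of $N$ electrons in $Y$ is at least $c_RN^2/|Y|-N$. The one-body operator with weight $\mathsf{m}$ maps $L^2$ to $L^\infty$ with norm at most $C_R$, by the Cauchy--Schwarz argument above. So its Hilbert--Schmidt norm on $Y$ is at most $C_R|Y|^{1/2}$. Summing over $N$ gives:
\begin{equation}\label{HSb}
\|\mathcal{T}_k(Y)\|_{\mathrm{HS}}\leq\e^{C_R|Y|}\sum_N(C_R|Y|)^N\e^{-c_RN^2/|Y|}\leq\e^{C_R|Y|(\ln n)^2}.
\end{equation}
In the same way, $\|U_{k,Q}\|_{\mathrm{HS}}\leq C_R$.

\medskip\noindent\textit{Step 4: The activities.} Insert $U_{k,Q}=P_Q+(U_{k,Q}-P_Q)$ into \eqref{Tdec} and expand the trace. In each term, let $X$ be the union of the blocks which do not carry a factor $P_Q$. Write $P_Q=|\Omega\rangle\langle\tilde\Omega|$, with bounded vectors and $\langle\tilde\Omega,\Omega\rangle=1$. Consecutive factors $P_Q$ contract to $1$. What remains is a vector $\Omega$ or $\tilde\Omega$ at each end of every run of blocks of $X$ over a given cell. These vectors are even because $Z$ is even, and all the operators are even. Hence the term factorizes, without signs, over the connected components of $X$. Let $K^{(n)}(b;X,\theta)$ be the sum of the at most $2^{|X|}$ terms with a given connected $X$. Then $\Xi=\Xi_{K^{(n)}(b)}$.

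Suppose that $X$ misses one of the $m$ time intervals. Each term is then a matrix element, bounded by $C^{|X|}$ times the product of the operator norms. By \eqref{UP} and \eqref{TY}:
\begin{equation}\label{Kb}
\|K^{(n)}(b;X)\|_0\leq(C\gamma)^{|X|},\qquad|K^{(n)}(b;X,0)|\leq(C\e^{-c\tau})^{|X|}.
\end{equation}
Moreover, the total charge in $X$ is zero at each time, which gives property (b).

Suppose now that $X$ meets all the intervals. We use Hilbert--Schmidt norms on its two thinnest time slices, which contain at most $2|X|/m$ blocks together. Since $m$ grows like a power of $n$, \eqref{HSb} shows that this costs at most $2^{|X|}$ for large $n$. So \eqref{Kb} holds again. As $C\gamma\leq R^{-1/3}$, the first part of the proposition follows.

\medskip\noindent\textit{Step 5: The dependence on $b$.} Around a local polymer, the magnetic connection is gauge equivalent to the symmetric gauge centred at a point of $X$. The activity is gauge invariant. It is therefore independent of $n$ and of the boundary conditions, and it satisfies (a). The same formula defines it for all $b\in I_R$.

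Consider first the term without stray paths. It is a product of one-cell matrix elements, and each of these can be computed in the gauge centred in its own cell. So this term is holomorphic for $|b|\leq r^{-2}$, with norm at most $(C\gamma)^{|X|}$. Each derivative on $I_R$ costs a factor $Cr^2$.

Every other term contains a factor $\e^{-c\tau}$ from \eqref{TY}. Continue it to the complex $b$ within distance $R^{-2}|X|^{-1}$ of $I_R$. On the cells of $X$, the imaginary vector potential is then at most $C/R$. It adds at most $C\tau R^{-2}$ to $\langle\mathsf{M}\rangle$. The change to the gauge centred in a cell, and its inverse, have norm at most $\e^{CNr/R}$ on $N$ bound electrons. So Steps 2--4 remain valid. Each derivative now costs $CR^2|X|$, and $\e^{-c\tau}$ absorbs any fixed power of $R$. Hence $\|\partial_b^sK(b;X)\|_0\leq R^{-|X|/4}$ for $s\leq p+1$ and large $R$. \qed

\end{document}
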